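\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\TV}{TV}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{Resolution of large entropy solutions into traveling waves and $N$-waves for hyperbolic systems of rich type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long-time behavior in $L^1$ of every bounded entropy solution with integrable data for strictly hyperbolic systems of rich type having a convex entropy. We assume no smallness, no bound on the variation, and neither genuine nonlinearity nor linear degeneracy. The solution converges to a superposition of scalar waves. When the flux is analytic, these are traveling waves and explicit $N$-waves. The same conclusion holds for all strictly hyperbolic systems, rich or not, if the total variation is small. The main tool for large solutions is a time-uniform estimate of the $L^1$ modulus of continuity in terms of the entropy dissipation.
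\end{abstract}

\section{Introduction}

Two mechanisms govern a hyperbolic system of conservation laws in one space dimension over long times: waves of different families separate, and shocks dissipate entropy. An integrable disturbance of a constant state is therefore expected to split into one wave for each characteristic family. This should be a traveling wave if the speed is constant along the wave curve, and an $N$-wave otherwise. The natural norm is $L^1$, in which neither kind of wave decays. For a scalar equation, results of this type are due to Lax \cite{La57} in the convex case, and to Liu and Pierre \cite{LP84} and Dafermos \cite{Da85} for non-convex fluxes.

For systems, the theory was developed for small data. Glimm and Lax \cite{GL70} proved decay for two genuinely nonlinear equations, and DiPerna \cite{Di75} obtained the convergence to $N$-waves. Liu \cite{Liu77,Liu20} treated $n$ equations whose fields are genuinely nonlinear or linearly degenerate, and Zumbrun \cite{Zu93} studied fluxes with inflection points. Kong and Yang \cite{KY03} showed that small classical solutions of weakly linearly degenerate systems tend to traveling waves. These works follow waves along characteristics. They require a bound on the variation, a structural hypothesis on each field, and usually a support or decay condition on the data.

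Much less is known for large data. Compensated compactness provides global solutions in $L^\infty$ \cite{Di83}, but neither their uniqueness nor a bound on their variation is known. Chen and Frid \cite{CF99} described such solutions on the scale $x\sim t$, where an integrable disturbance is invisible. Talamini \cite{Ta25} recently proved a dispersive decay estimate for vanishing viscosity solutions of two equations. Peng and Yang \cite{PY12} obtained $L^1$ convergence to traveling waves for a class of linearly degenerate rich systems, by means of a solution formula (see \cite{LPR09}) which is available because these systems have no shocks. To our knowledge, the asymptotic profile in $L^1$ has not been identified for large bounded solutions of systems with shocks.

In this paper we prove the expected resolution for all bounded entropy solutions of rich systems, and also for solutions of small variation of arbitrary strictly hyperbolic systems. The main results are Theorems \ref{T5.1} and \ref{T5.2}. The first holds for every smooth flux. For an analytic flux, the second states that
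\[
u(t,\cdot)=\bar u+\sum \text{traveling waves}+\sum N\text{-waves}+o(1)\quad\text{in } L^1(\R)
\]
as $t\to+\infty$, with exactly one term for each family. For instance, it applies to all solutions constructed by DiPerna in nonlinear elasticity from bounded integrable data, however large.

The main difficulty for large solutions is that oscillations on ever finer scales might be created as $t\to+\infty$. We exclude this in Theorem \ref{T3.1} by doubling the space variable and measuring distances in a Lagrangian coordinate which depends on a kinetic variable. The construction combines the discontinuous entropies of Perthame and Tzavaras \cite{PT00} (see also \cite{AMT25}), exponential weights in the spirit of Lax \cite{La71}, and the Lagrangian coordinates of \cite{LPR09,PY12}. We now describe the setting.

Consider the Cauchy problem
\begin{equation}\label{sys}
\pa_tu+\pa_xf(u)=0,\quad t>0,\ x\in\R,\qquad u(0,x)=u^0(x).
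\end{equation}
The flux $f$ is smooth on a convex open set $\mathcal O\subset\R^n$, and $f'(u)$ has real eigenvalues $\lambda_1(u)<\dots<\lambda_n(u)$. We fix $\bar u\in\mathcal O$ and always assume that $u^0-\bar u\in L^1(\R)$. We write $\|\cdot\|_p$ for the norm of $L^p(\R)$. Bounded weak solutions are taken weakly-$*$ continuous in time.

Let $R_i:I_i\to\mathcal O$ be a regular parametrization of the $i$th wave curve, that is, of the integral curve of the $i$th eigenvector field with $R_i(0)=\bar u$. Here $I_i=[a_i,b_i]$ and $a_i<0<b_i$. Put
\[
\bar\lambda_i=\lambda_i(\bar u),\qquad \bar r_i=R_i'(0),\qquad g_i(s)=\int_0^s\lambda_i(R_i(\xi))\md\xi,\qquad Q=I_1\times\dots\times I_n .
\]
We denote by $S^i_t$ the semigroup of Kruzhkov \cite{Kr70} for the scalar equation
\begin{equation}\label{scalar}
\pa_tv+\pa_xg_i(v)=0,
\end{equation}
acting on integrable functions with values in $I_i$. It preserves the order and the mass $\int v\md x$, and it is a contraction in $L^1$.

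System \eqref{sys} is \emph{rich} on $Q$ if it has coordinates of Riemann invariants. This means that there is a diffeomorphism $w\mapsto U(w)$ from a neighborhood of $Q$ into $\mathcal O$ such that $\pa_iU=\pa U/\pa w_i$ is an $i$th eigenvector of $f'(U)$, and $U(se_i)=R_i(s)$, where $(e_i)$ is the canonical basis. Such coordinates exist locally for every system of two equations. We regard functions of $u$ as functions of $w$. Then $(E,F)$ is an entropy pair if and only if
\begin{equation}\label{ent}
\pa_jF=\lambda_j\pa_jE,\qquad 1\le j\le n.
\end{equation}

\begin{defin}\label{D1}
Let $u=U(w)$ and $u^0=U(w^0)$, where $w$ and $w^0$ are measurable with values in $Q$. For an entropy pair $(E,F)$, define the distribution $\mu_E$ on $\R^2$ by
\[
\langle\mu_E,\phi\rangle=-\int_0^\infty\!\!\int_\R\big(E(w)\pa_t\phi+F(w)\pa_x\phi\big)\md x\md t-\int_\R E(w^0)\phi(0,x)\md x .
\]
We call $u$ an entropy solution if $\mu_E\le0$ for every smooth entropy pair on $Q$ whose Hessian $D_u^2E$ is nonnegative on $U(Q)$.
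\end{defin}

We use the following classical facts on rich systems (see \cite[Chapter 12]{Se00} and \cite{Ts90}).

\begin{prop}\label{P1.1}
Let the system be rich on $Q$.

\noindent(1) For each $i$ there is a smooth function $N_i>0$ on $Q$ such that $N_i(se_i)=1$ and $\pa_j(\lambda_iN_i)=\lambda_j\pa_jN_i$ for $j\ne i$.

\noindent(2) Given smooth functions on the $n$ coordinate segments through $w^*\in Q$, which agree at $w^*$, there is a unique smooth entropy on $Q$ taking these values. It depends smoothly on $w^*$ and on parameters in the data. The same uniqueness holds on a slice $w_i=\mathrm{const}$ for the equations \eqref{ent} with $j\neq i$.
\end{prop}

For general systems we use the theorem of Bianchini and Bressan \cite[Theorem 1]{BB05}.

\begin{prop}\label{P1.2}
If $\TV(u^0)\le\delta$ and $\delta$ is small, the problem
\begin{equation}\label{visc}
\pa_tu^\eps+\pa_xf(u^\eps)=\eps\,\pa_x^2u^\eps,\qquad u^\eps(0)=u^0
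\end{equation}
has a global solution, with $\TV(u^\eps(t))\le C\delta$ and $\|u^\eps(t)-\bar u\|_1\le C\|u^0-\bar u\|_1$ uniformly in $t$ and $\eps$. As $\eps\to0$, $u^\eps$ converges in $L^1_{loc}$ to a weak solution $u$ of \eqref{sys}, which satisfies the same bounds and is Lipschitz in time with values in $L^1$.
\end{prop}

Our results hold in each of the following two cases.
\begin{itemize}
\item[(A)] The system is rich on $Q$ and has an entropy with positive definite Hessian on $\mathcal O$. The function $u$ is any entropy solution in the sense of Definition \ref{D1}.
\item[(B)] The system is only strictly hyperbolic, $\TV(u^0)$ is sufficiently small, and $u$ is the solution of Proposition \ref{P1.2}.
\end{itemize}

\begin{remark}
In case (A) the box $Q$ is arbitrarily large, and the ranges of different eigenvalues over $Q$ may overlap. Every bounded almost everywhere limit of solutions of \eqref{visc} with values in $U(Q)$ is an entropy solution. We do not address existence or uniqueness in this case, and strict hyperbolicity excludes the vacuum in gas dynamics. We give no rate of convergence.
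\end{remark}

Sections 2 and 3 concern case (A). They contain uniform $L^1$ estimates and the stability under translations. In Section 4 we show, in both cases, that the characteristic fields decouple for large times. Section 5 is devoted to the asymptotic profiles, and Section 6 to two examples.

\section{Entropy kernels and $L^1$ estimates}

In this section and the next we are in case (A). The positive constants $c$ and $C$ depend only on the system and on $Q$.

Let $\eta$ be the entropy given in (A). After subtracting an affine function, we have $c|w|^2\le\eta\le C|w|^2$ on $Q$, and its flux is bounded by $C\eta$. The distribution $\mu=-\mu_\eta$ is a nonnegative measure. For every smooth entropy $E$ and every $A\ge0$, applying Definition \ref{D1} to $E+CA\eta$ gives
\begin{equation}\label{semi}
D_u^2E\ge-A\,\mathrm{Id}\quad\Longrightarrow\quad\mu_E\le CA\,\mu .
\end{equation}

We call \emph{$i$-kernel} a smooth pair $(\Theta,\Xi)(\xi,w)$ on $I_i\times Q$ which is an entropy pair for each $\xi$ and satisfies
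\[
\Theta(w_i,w)=N_i(w),\qquad \Xi(w_i,w)=\lambda_i(w)N_i(w).
\]

\begin{lemma}\label{L2.1}
Let $(\Theta,\Xi)$ be an $i$-kernel, let $k\in I_i$, and put
\begin{equation}\label{sup}
(E,F)(w)=\int_k^{w_i}\gamma(\xi)\,(\Theta,\Xi)(\xi,w)\md\xi .
\end{equation}
If $\gamma$ is smooth, then $(E,F)$ is a smooth entropy pair. If $|\gamma|\le A$ and $\gamma(\xi)+A\xi$ is nondecreasing, with $\gamma$ not necessarily continuous, then $\mu_E\le CA\mu$. Here $C$ also depends on the kernel.
\end{lemma}

\begin{proof}
For smooth $\gamma$ we have
\[
\pa_jE=\delta_{ij}\gamma(w_i)N_i+\int_k^{w_i}\gamma\,\pa_j\Theta\md\xi,\qquad
\pa_jF=\delta_{ij}\gamma(w_i)\lambda_iN_i+\int_k^{w_i}\gamma\,\lambda_j\pa_j\Theta\md\xi,
\]
which gives \eqref{ent}. Differentiating once more and changing variables, we find
\[
D_u^2E=\gamma'(w_i)N_i\,\nabla_uw_i\otimes\nabla_uw_i+O(\sup|\gamma|).
\]
Thus the inequality follows from \eqref{semi}. In general we regularize $\gamma$, keeping both conditions, and the pairs \eqref{sup} converge uniformly on $Q$.
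\end{proof}

We need two kernels. The first is close to the kernel of the scalar equation. The second is positive on the whole box, and its speed is close to $\lambda_i$.

\begin{lemma}\label{L2.2}
There are $i$-kernels $(\theta_i,\vartheta_i)$ and $(\Theta_i,\Xi_i)$, $1\le i\le n$, such that
\begin{gather}
|\theta_i(\xi,w)-1|+|\vartheta_i(\xi,w)-g_i'(\xi)|\le C\sum_{j\ne i}|w_j|,\label{k1}\\
\Theta_i\ge c,\qquad \Theta_i(\xi,w)\Xi_j(\zeta,w)-\Xi_i(\xi,w)\Theta_j(\zeta,w)\ge c\quad\text{for } i<j.\label{k2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\theta_i(\xi,\cdot)$ be the entropy which equals $N_i$ on the $n$ coordinate segments through $\xi e_i$. Normalize its flux by $\vartheta_i(\xi,\xi e_i)=g_i'(\xi)$. On the slice $w_i=\xi$, the pair $(N_i,\lambda_iN_i)$ satisfies \eqref{ent} for $j\ne i$, so it coincides there with $(\theta_i,\vartheta_i)$ by Proposition \ref{P1.1}. Hence we have an $i$-kernel. On the $i$th axis $\theta_i=1$, and therefore $\vartheta_i$ is constant and equal to $g_i'(\xi)$. This gives \eqref{k1}.

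For $\kappa>0$ define
\[
(\Theta_i,\Xi_i)(\xi,w)=(\theta_i,\vartheta_i)(\xi,w)+\int_\xi^{w_i}\kappa\sinh(\kappa(\zeta-\xi))\,(\theta_i,\vartheta_i)(\zeta,w)\md\zeta .
\]
This is an $i$-kernel by Lemma \ref{L2.1}. Put $r=|w_i-\xi|$. Since
\[
(\theta_i,\vartheta_i)(\zeta,w)=(N_i,\lambda_iN_i)(w)+O(|\zeta-w_i|),
\]
we obtain, with $C$ independent of $\kappa$,
\[
\big|(\Theta_i,\Xi_i)-\cosh(\kappa r)(N_i,\lambda_iN_i)\big|
\le C\Big(r+\int_0^r\kappa\sinh(\kappa s)(r-s)\md s\Big)=C\,\frac{\sinh(\kappa r)}{\kappa}.
\]
For large $\kappa$ it follows that $\Theta_i\ge N_i/2$ and $|\Xi_i/\Theta_i-\lambda_i(w)|\le C/\kappa$. The differences $\lambda_j(w)-\lambda_i(w)$, $i<j$, have a positive lower bound on $Q$. Hence \eqref{k2} holds once $\kappa$ is fixed large enough.
\end{proof}

The next lemma is the interaction estimate of Bony \cite{Bo87}. We write $\|\nu\|$ for the total variation of a measure.

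\begin{lemma}\label{L2.3}
Let $E,F,\tilde E,\tilde F$ be bounded functions in $L^\infty(\R^+;L^1(\R))$. Suppose that $\nu=\pa_tE+\pa_xF$ and $\tilde\nu=\pa_t\tilde E+\pa_x\tilde F$ are finite measures on $(0,\infty)\times\R$, and that $E\tilde F-F\tilde E\ge0$. Then
\[
\int_0^\infty\!\!\int_\R(E\tilde F-F\tilde E)\md x\md t\le2\big(\|E\|_{L^\infty L^1}+\|\nu\|\big)\big(\|\tilde E\|_{L^\infty L^1}+\|\tilde\nu\|\big).
\]
\end{lemma}

\begin{proof}
After mollification in $(t,x)$,
\[
\frac{\mathrm d}{\mathrm dt}\iint_{x<y}E(x)\tilde E(y)=\int_\R(E\tilde F-F\tilde E)+\iint_{x<y}\big(\nu(x)\tilde E(y)+E(x)\tilde\nu(y)\big).
\]
Integrate over a compact interval of $(0,\infty)$, remove the mollification, and let the interval increase.
\end{proof}

\begin{theorem}\label{T2.1}
In case (A), we have
\begin{gather}
\|\mu\|+\|w\|_{L^\infty(\R^+;L^1(\R))}\le C\|w^0\|_1,\label{L1}\\
\int_0^\infty\!\!\int_\R|w_iw_j|\md x\md t\le C\|w^0\|_1^2,\qquad i\ne j.\label{trans}
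\end{gather}
\end{theorem}

\begin{proof}
Suppose that $E\ge0$, $|F|\le\Lambda E$ and $\mu_E\le\nu$, where $\nu\ge0$ is a finite measure. Test with a cut-off in time multiplied by $\chi(|x|+\Lambda t-R)$, where $\chi$ decreases from $1$ to $0$. Letting $R\to\infty$ gives, for almost all $t$,
\begin{equation}\label{bal}
\int_\R E(w(t))\md x+(\nu-\mu_E)([0,t)\times\R)\le\int_\R E(w^0)\md x+\|\nu\| .
\end{equation}
With $E=\eta$ and $\nu=0$ we get $\|\mu\|\le C\|w^0\|_2^2\le C\|w^0\|_1$. Next let
\[
(E_i,F_i)=\int_0^{w_i}\sgn(\xi)\,(\Theta_i,\Xi_i)(\xi,w)\md\xi .
\]
Then $c|w_i|\le E_i\le C|w_i|$ and $|F_i|\le CE_i$. Moreover $\mu_{E_i}\le C\mu$ by Lemma \ref{L2.1}. Hence \eqref{bal} yields \eqref{L1} and $\|\mu_{E_i}\|\le C\|w^0\|_1$. Finally, \eqref{k2} gives $E_iF_j-F_iE_j\ge c|w_iw_j|$ for $i<j$, and \eqref{trans} follows from Lemma \ref{L2.3}.
\end{proof}

\section{$L^1$ stability under translations}

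Let $\cT\subset(0,\infty)$ be the set of Lebesgue points of $t\mapsto w(t)\in L^1(\R)$. It has full measure. For $v\in L^1(\R)$ put
\[
\omega(v,\eps)=\sup_{|h|\le\eps}\|v(\cdot+h)-v\|_1 .
\]
For a scalar equation this modulus decreases in time. For a system, shocks of one family create waves of the others. The following theorem bounds their effect at all scales at once.

\begin{theorem}\label{T3.1}
In case (A), for each $i$, all $\eps>0$ and all $s<t$ in $\cT$,
\[
\omega(w_i(t),\eps)\le C\,\omega(w_i(s),\eps)+C\,\mu([s,t]\times\R).
\]
The constant $C$ does not depend on $\eps$, $s$, $t$ or the solution.
\end{theorem}

The proof rests on two lemmas. Fix $i$ and $\eps$, and write $I=I_i$. We introduce the following functions of $(t,x,\xi)$, with $\xi\in I$:
\[
(\rho,\pi)=(\Theta_i,\Xi_i)(\xi,w),\qquad(\rho_+,\pi_+)=(\rho,\pi)\mathbf 1_{\xi<w_i},\qquad(\rho_-,\pi_-)=(\rho,\pi)\mathbf 1_{\xi\ge w_i}.
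\]
The Lagrangian distance at level $\xi$ is
\[
d=d(t,x,y,\xi)=\int_y^x\rho(t,z,\xi)\md z .
\]
Since $c\le\rho\le C$ and $|\pa_\xi\rho|\le C$, it satisfies
\begin{equation}\label{dist}
c|x-y|\le|d|\le C|x-y|,\qquad|\pa_\xi d|\le C|x-y| .
\end{equation}
Choose a nonnegative $K_1\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $K(r)=\eps^{-1}K_1(r/\eps)$. Then
\begin{equation}\label{ker}
\eps^{-1}\mathbf 1_{|x-y|\le c\eps}\le K(d),\qquad K(d)+\eps|K'(d)|\le C\eps^{-1}\mathbf 1_{|x-y|\le C\eps}.
\end{equation}
We define
\[
\Phi(t)=\int_I\iint_{\R^2}K(d)\,\rho_+(t,x,\xi)\,\rho_-(t,y,\xi)\md x\md y\md\xi .
\]

\begin{lemma}\label{L3.1}
For $t\in\cT$, we have $c\,\omega(w_i(t),\eps)\le\Phi(t)\le C\,\omega(w_i(t),\eps)$.
\end{lemma}

\begin{proof}
The function $D(h)=\|w_i(t,\cdot+h)-w_i(t)\|_1$ is even and subadditive. In particular, moduli at comparable values of $\eps$ are comparable. Since $w_i(t)\in L^1$,
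\[
\int_\R\int_I\mathbf 1_{\xi<w_i(t,y+h)}\mathbf 1_{\xi\ge w_i(t,y)}\md\xi\md y=\int_\R\big(w_i(t,y+h)-w_i(t,y)\big)^+\md y=\tfrac12D(h).
\]
The upper bound follows from \eqref{ker}. So does $\Phi(t)\ge c'\eps^{-1}\int_{-c\eps}^{c\eps}D(h)\md h$, for some $c'>0$. For $0\le h\le c\eps$, averaging $D(h)\le D(h')+D(h-h')$ over $h'\in[0,c\eps]$ gives $D(h)\le C\Phi(t)$. This proves the lower bound.
\end{proof}

\begin{lemma}\label{L3.2}
For $s<t$ in $\cT$, we have $\Phi(t)\le\Phi(s)+C\mu([s,t]\times\R)$.
\end{lemma}

\begin{proof}
Convolve $\rho,\pi,\rho_\pm,\pi_\pm$ in $(t,x)$ with a nonnegative mollifier of width $\delta<s$, and keep the same letters. Let $d$ and $\Phi_\delta$ be built from the mollified functions, and let $\mu_\delta$ be the mollification of $\mu$. The bounds \eqref{dist} and \eqref{ker} remain valid. Each of the six functions differs from its value at $w=0$ by an element of $L^\infty_t(L^1(\R\times I))$, and $|\pi_\pm|\le C\rho_\pm$. Thus all integrals below converge absolutely.

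Put $\Sigma_\pm=\pa_t\rho_\pm+\pa_x\pi_\pm$ and $\Sigma=\Sigma_++\Sigma_-$. Applying \eqref{semi} to $\pm\Theta_i(\xi,\cdot)$, and Lemma \ref{L2.1} with $k=a_i$, we get
\begin{equation}\label{src}
|\Sigma|\le C\mu_\delta,\qquad\int_I\gamma(\xi)\Sigma_+\md\xi\le CA\mu_\delta\quad\text{if }|\gamma|\le A,\ \gamma'\ge-A .
\end{equation}
Here derivatives in $\xi$ are taken in the sense of distributions. These inequalities hold at every point $(t,x)$, so $\gamma$ may be chosen differently at each point.

We now display only the space variables. We have
\[
\pa_xd=\rho(x),\qquad\pa_yd=-\rho(y),\qquad\pa_td=\pi(y)-\pi(x)+\int_y^x\Sigma(z)\md z .
\]
Differentiate $\Phi_\delta$, replace $\pa_t\rho_\pm$ by $\Sigma_\pm-\pa_x\pi_\pm$, and integrate by parts in $x$ and $y$. The result is $\Phi_\delta'=A_1+A_2+A_3$, where
\begin{align*}
A_1&=\iiint K'(d)\big[B(x)\rho_-(y)+B(y)\rho_+(x)\big]\md x\md y\md\xi,\\
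A_2&=\iiint K'(d)\,\rho_+(x)\rho_-(y)\int_y^x\Sigma(z)\md z\md x\md y\md\xi,\\
A_3&=\iint\big(\gamma_+\Sigma_++\gamma_-\Sigma_-\big)\md x\md\xi,
\end{align*}
with $B=\rho\pi_+-\pi\rho_+=\pi\rho_--\rho\pi_-$ and
\[
\gamma_+(x,\xi)=\int_\R K(d)\rho_-(y)\md y,\qquad\gamma_-(y,\xi)=\int_\R K(d)\rho_+(x)\md x .
\]

Before mollification, $B$ vanishes identically. Hence $B\to0$ in $L^1((s,t)\times\R\times I)$ as $\delta\to0$. Since $|A_1|\le C\eps^{-1}\|B\|_{L^1(\R\times I)}$, the time integral of $A_1$ tends to zero for fixed $\eps$.

For a given $z$, the set of pairs $(x,y)$ such that $|x-y|\le C\eps$ and $z$ lies between $x$ and $y$ has measure at most $C\eps^2$. Thus \eqref{ker} and \eqref{src} give $|A_2|\le C\int_\R\mu_\delta\md z$.

The jumps of $\rho_\pm$ in $\xi$ have a sign: $\pa_\xi\rho_-\ge-C$ and $\pa_\xi\rho_+\le C$, and mollification preserves these inequalities. Moreover $|\pa_\xi K(d)|\le C\eps^{-1}\mathbf 1_{|x-y|\le C\eps}$ by \eqref{dist} and \eqref{ker}. Consequently
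\[
0\le\gamma_\pm\le C,\qquad\pa_\xi\gamma_+\ge-C,\qquad\pa_\xi(-\gamma_-)\ge-C .
\]
Writing $\gamma_-\Sigma_-=\gamma_-\Sigma+(-\gamma_-)\Sigma_+$ and using \eqref{src}, we obtain $A_3\le C\int_\R\mu_\delta\md x$.

It remains to integrate over $(s,t)$ and let $\delta\to0$. At a time in $\cT$, the mollification errors of $\rho_\pm$ tend to zero in $L^1(\R\times I)$, and the mollified distance converges uniformly. Hence $\Phi_\delta\to\Phi$ at $s$ and $t$, and the lemma follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3.1}.} Combine Lemmas \ref{L3.1} and \ref{L3.2}. \hfill$\Box$

\medskip
We now set $\Omega(T,\eps)=\sup\{\omega(w(t),\eps):t\in\cT,\ t\ge T\}$. In what follows, $\varphi_\eps$ is a standard even mollifier on $\R$ supported in $(-\eps,\eps)$.

\begin{corol}\label{C3.1}
We have
\begin{gather}
\lim_{\eps\to0}\ \lim_{T\to+\infty}\Omega(T,\eps)=0,\label{equi}\\
\|w(t)-w(t')\|_1\le C\,\Omega(T,\eps)\quad\text{for } t,t'\in\cT\cap[T,\infty),\ |t-t'|\le3\eps.\label{time}
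\end{gather}
\end{corol}

\begin{proof}
For $s\in\cT$, Theorem \ref{T3.1} bounds the left side of \eqref{equi} by $C\mu([s,\infty)\times\R)$, because $\omega(w(s),\eps)\to0$ as $\eps\to0$. This bound tends to zero as $s\to+\infty$, since $\mu$ is finite. For almost every time larger than $T$ we have
\[
\|u-u*\varphi_\eps\|_1\le C\Omega(T,\eps),\qquad\|\pa_t(u*\varphi_\eps)\|_1=\|f(u)*\varphi_\eps'\|_1\le C\eps^{-1}\Omega(T,\eps).
\]
The first inequality also holds at $t$ and $t'$, and \eqref{time} follows.
\end{proof}

\section{Asymptotic decoupling of the characteristic fields}

From now on both cases are treated together. In case (B) we take the intervals $I_i$ small and use the normalized coordinates (see \cite{LZK94})
\begin{equation}\label{norm}
U(w)=\bar u+\sum_{i=1}^n\big(R_i(w_i)-\bar u\big).
\end{equation}
If $\TV(u^0)$ is small, we may write $u=U(w)$ with $w\in Q$. We put $\cT=(0,\infty)$ in this case. Proposition \ref{P1.2} gives $\Omega(T,\eps)\le C\eps$, so \eqref{equi} holds, and the proof of \eqref{time} is unchanged.

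Let $G_i(a,k)=\sgn(a-k)(g_i(a)-g_i(k))$. We first show that $w_i$ satisfies the entropy inequalities of \eqref{scalar} up to errors which are integrable over all times.

\begin{lemma}\label{L4.1}
In cases (A) and (B), there are a finite measure $\nu\ge0$ and a nonnegative $\Gamma\in L^1(\R^+\times\R)$ such that
\begin{equation}\label{kr}
-\iint\big(|w_i-k|\pa_t\phi+G_i(w_i,k)\pa_x\phi\big)\le\int\phi\md\nu+\iint\Gamma\big(|\pa_t\phi|+|\pa_x\phi|\big)
\end{equation}
for all $i$, all $k\in I_i$ and all Lipschitz $\phi\ge0$ with compact support in $(0,\infty)\times\R$.
\end{lemma}

\begin{proof}
{\it Case (A).} The pair $(E,F)=\int_0^{w_i}\sgn(\xi-k)(\theta_i,\vartheta_i)(\xi,w)\md\xi$ satisfies $\mu_E\le C\mu$ by Lemma \ref{L2.1}. By \eqref{k1},
\[
\big|E-|w_i-k|+|k|\big|+\big|F-G_i(w_i,k)+G_i(0,k)\big|\le C\sum_{j\ne i}|w_iw_j| .
\]
By Theorem \ref{T2.1}, we may take $\nu=C\mu$ and $\Gamma=C\sum_{j\ne l}|w_jw_l|$.

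\medskip
{\it Case (B).} Consider first a solution $u$ of \eqref{visc} with $\eps=1$ whose data have variation at most $\delta$. We use two further results from \cite{BB05}. The first is the gradient decomposition of Sections 4--6 and 10 of that paper. There is $\hat t>0$, depending only on $\delta$ and the system, such that for $t\ge\hat t$,
\begin{gather*}
\pa_xu=\sum_k\alpha_k\tilde r_k,\qquad|\tilde r_k-r_k(u)|\le C|\alpha_k|,\qquad|\alpha_k|\le C|\pa_xu|\le C\delta,\\
\pa_t\alpha_k+\pa_x(\tilde\lambda_k\alpha_k)-\pa_x^2\alpha_k=\sigma_k,\qquad|\tilde\lambda_k-\bar\lambda_k|\le C\delta,\\
\|\alpha_k(\hat t)\|_1+\int_{\hat t}^\infty\|\sigma_k\|_1\md t\le C\delta,
\end{gather*}
where $r_k(u)$ is the $k$th unit eigenvector. The second is \cite[Lemma 7.1]{BB05}. If $\pa_tz_l+\pa_x(c_lz_l)-\pa_x^2z_l=h_l$ for $l=1,2$, and $\inf c_2-\sup c_1\ge c>0$, then
\begin{equation}\label{bb}
\int_{\hat t}^T\|z_1z_2\|_1\md t\le\frac1c\prod_{l=1,2}\Big(\|z_l(\hat t)\|_1+\int_{\hat t}^T\|h_l\|_1\md t\Big).
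\end{equation}

Let $W=U^{-1}$ and $w=W(u)$. Then
\begin{align}
\Psi_i&:=\pa_tw_i+\pa_xg_i(w_i)-\pa_x^2w_i\label{psi}\\
&\phantom{:}=\nabla W_i(u)\big(g_i'(w_i)\,\mathrm{Id}-f'(u)\big)\pa_xu-D^2W_i(u)(\pa_xu,\pa_xu)\nonumber\\
&\phantom{:}=\sum_k\alpha_k\big(g_i'(w_i)-\lambda_k(u)\big)\nabla W_i(u)\cdot r_k(u)+O(|\pa_xw|^2).\nonumber
\end{align}
The coefficient of $\alpha_k$ vanishes on the $k$th axis. Indeed, its first factor vanishes there if $k=i$, and its second factor if $k\ne i$. Hence
\[
|\Psi_i|\le C\sum_{j\ne k}|w_j\alpha_k|+C|\pa_xw|^2 .
\]
Let $M=\sum_i\|w_i(\hat t)\|_1$ and $J=\sum_i\int_{\hat t}^T\|\Psi_i\|_1\md t$. The quantity $J$ is finite for finite $T$, since $|\Psi_i|\le C|\pa_xu|$. Multiplying \eqref{psi} by $w_i$ and using $|w|\le C\delta$, we get
\[
\int_{\hat t}^T\|\pa_xw\|_2^2\md t\le C\delta(M+J).
\]
For $j\ne k$, apply \eqref{bb} to $w_j$ and $\alpha_k$. Their speeds $g_j(w_j)/w_j$ and $\tilde\lambda_k$ are separated when $\delta$ is small. This gives $\int_{\hat t}^T\|w_j\alpha_k\|_1\md t\le C\delta(M+J)$. Therefore $J\le C\delta(M+J)$. For small $\delta$ we conclude that $J\le CM$, uniformly in $T$.

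Now apply this to $u^\eps(\eps t,\eps x)$, whose data have the same variation as $u^0$. In the original variables, $\Psi_i^\eps=\pa_tw_i^\eps+\pa_xg_i(w_i^\eps)-\eps\pa_x^2w_i^\eps$ satisfies
\[
\int_{\eps\hat t}^\infty\|\Psi_i^\eps\|_1\md t\le C\|w^\eps(\eps\hat t)\|_1\le C\|u^0-\bar u\|_1 .
\]
Along a subsequence, $\sum_i|\Psi_i^\eps|\mathbf 1_{t>\eps\hat t}$ converges weakly to a finite measure $\nu$. Passing to the limit in
\[
\pa_t|w_i^\eps-k|+\pa_xG_i(w_i^\eps,k)\le\eps\pa_x^2|w_i^\eps-k|+|\Psi_i^\eps|,
\]
we obtain \eqref{kr} with $\Gamma=0$.
\end{proof}

The next proof uses the doubling of variables of \cite{Kr70}, with errors in divergence form as in Bouchut and Perthame \cite{BP98}. Property \eqref{equi} is what allows these errors to be absorbed.

\begin{theorem}\label{T4.1}
In cases (A) and (B), for each $i$,
\[
\Delta_i(T):=\sup_{\tau\in\cT,\ \tau\ge T}\big\|w_i(\tau)-S^i_{\tau-T}\,w_i(T)\big\|_1\longrightarrow0\quad\text{as } T\to+\infty,\ T\in\cT .
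\]
\end{theorem}

\begin{proof}
Fix $T\in\cT$ and $\eps>0$. Put $v(s)=S^i_{s-T}w_i(T)$ and $\Omega=\Omega(T,\eps)$. By contraction, $\omega(v(s),\eps)\le\Omega$. The proof of \eqref{time} then gives $\|v(s)-v(s')\|_1\le C\Omega$ for $|s-s'|\le3\eps$. In particular $\|w_i(\tau)-v(\tau)\|_1\le C\Omega$ if $\tau\le T+2\eps$.

Suppose now that $\tau>T+2\eps$. Let $\psi$ be the continuous function which vanishes outside $[T+\eps,\tau+\eps]$, equals $1$ on $[T+2\eps,\tau]$, and is affine on the two remaining intervals. Take
\[
\phi=\psi(t)\varphi_\eps(t-s)\varphi_\eps(x-y).
\]
Use \eqref{kr} with $k=v(s,y)$ and integrate in $(s,y)$. Use the entropy inequality for $v$ with $k=w_i(t,x)$ and integrate in $(t,x)$. In the sum, the derivatives of $\varphi_\eps$ cancel on the left, and we obtain
\[
H(\tau)-H(T+\eps)\le\nu([T,\infty)\times\R)+\frac C\eps\int_T^\infty\|\Gamma(t)\|_1\md t,
\]
where
\[
H(r)=\frac1\eps\int_r^{r+\eps}\iiint\varphi_\eps(t-s)\varphi_\eps(x-y)\,|w_i(t,x)-v(s,y)|\md y\md s\md x\md t .
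\]
The moduli of continuity of $w_i$ and $v$ in space and time give $H(T+\eps)\le C\Omega$ and $\|w_i(\tau)-v(\tau)\|_1\le H(\tau)+C\Omega$. Hence
\[
\Delta_i(T)\le C\Omega(T,\eps)+\nu([T,\infty)\times\R)+\frac C\eps\int_T^\infty\|\Gamma(t)\|_1\md t .
\]
Let first $T\to+\infty$ and then $\eps\to0$, and use \eqref{equi}.
\end{proof}

\section{Long-time behaviors of entropy solutions}

Theorem \ref{T4.1} compares $w_i$ with a scalar solution which changes with $T$. To obtain a single limit, we describe the nonnegative solutions of \eqref{scalar} for an arbitrary smooth flux. In the two lemmas below we drop the index $i$. Let $X^+$ be the set of integrable functions with values in $[0,b]$. Let $a^*$ be the largest $a\in[0,b]$ such that $g'$ is constant on $[0,a]$.

\begin{lemma}\label{L5.1}
Let $v_0\in X^+$ and $k>0$ with $k\ge a^*$. Then $\|(S_tv_0-k)^+\|_1\to0$ as $t\to+\infty$.
\end{lemma}

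\begin{proof}
Let $v=S_tv_0$, and suppose first that $a^*<k\le b$. Following Tartar \cite{Ta79}, we use the pairs $(v,g(v))$ and $(g(v),\int_0^vg'^2)$. Their productions are finite measures, being bounded by a multiple of the dissipation of $v^2$. Their determinant is $D(v)$, where
\[
D(s)=s\int_0^sg'^2-g(s)^2=\frac12\int_0^s\!\!\int_0^s\big(g'(\xi)-g'(\zeta)\big)^2\md\xi\md\zeta .
\]
By Lemma \ref{L2.3}, $D(v)\in L^1(\R^+\times\R)$. Since $D(s)\ge D(k)>0$ for $s\ge k$, the nonincreasing function $t\mapsto\|(v(t)-k)^+\|_1$ is integrable. Hence it tends to zero. The case $k>b$ is trivial. If $k=a^*>0$, we use
\[
\|(v-a^*)^+\|_1\le\|(v-k')^+\|_1+\frac{k'-a^*}{a^*}\|v_0\|_1,\qquad k'>a^*,
\]
and let $t\to+\infty$, then $k'\to a^*$.
\end{proof}

For power-like fluxes the next lemma goes back to \cite{LP84}. Our proof uses a discrete form of the lap number principle \cite{Ma82}.

\begin{lemma}\label{L5.2}
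If $a^*=0$, then for all $v_0,\tilde v_0\in X^+$,
\[
\lim_{t\to+\infty}\|S_tv_0-S_t\tilde v_0\|_1=\Big|\int_\R(v_0-\tilde v_0)\md x\Big| .
\]
\end{lemma}

\begin{proof}
The lower bound follows from the conservation of mass. For the upper bound, multiply the datum of larger mass by a factor in $[0,1]$ and use the contraction. This reduces the problem to equal masses. By density, we may also assume that $v_0$ and $\tilde v_0$ are step functions with dyadic breakpoints, supported in a common interval of integer length $h$. Then $\int_{-\infty}^x(v_0-\tilde v_0)$ has a finite number $L$ of monotone pieces. Adding a linear function to $g$ only translates the solutions, so we may assume $g'>0$.

Approximate both solutions on a fine dyadic mesh by the upwind scheme
\[
v_j^{l+1}=v_j^l-r\big(g(v_j^l)-g(v_{j-1}^l)\big),\qquad r=\Delta t/\Delta x,\quad r\max g'\le1 .
\]
This scheme is monotone and converges in $L^1$ at each time to the Kruzhkov solution \cite{CM80}. The sums $V_j^l=\Delta x\sum_{j'\le j}v_{j'}^l$ satisfy $V_j^{l+1}=V_j^l-\Delta t\,g(v_j^l)$. By the mean value theorem, $Z=V-\tilde V$ satisfies
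\begin{equation}\label{cvx}
Z_j^{l+1}=(1-c_j^l)Z_j^l+c_j^lZ_{j-1}^l,\qquad0\le c_j^l\le1 .
\end{equation}
Thus $Z^{l+1}$ is obtained by evaluating the piecewise affine interpolant of $Z^l$ at the nondecreasing sequence of points $j-c_j^l$. This cannot increase the number of monotone pieces. Hence
\[
\Delta x\sum_j|v_j^l-\tilde v_j^l|=\TV(Z^l)\le2L\sup_j|Z_j^l| .
\]
Put $j_0=h/\Delta x$. Initially $V_{j-j_0}\le\tilde V_j\le V_{j+j_0}$. These inequalities persist, since \eqref{cvx} applies to any two discrete solutions and preserves signs. Therefore $|Z_j^l|\le V_{j+j_0}^l-V_{j-j_0}^l$. Letting $\Delta x\to0$, we find for every $k>0$
\[
\|S_tv_0-S_t\tilde v_0\|_1\le2L\sup_x\int_{x-h}^{x+h}S_tv_0\le2L\big(2hk+\|(S_tv_0-k)^+\|_1\big).
\]
We conclude by Lemma \ref{L5.1}, letting $t\to+\infty$ and then $k\to0$.
\end{proof}

The corresponding statements for nonpositive solutions follow on replacing $g(s)$ by $-g(-s)$. We say that the half-curve $(i,\pm)$ is \emph{linear} if $\lambda_i(R_i(\pm s))$ is constant for small $s\ge0$. We write $w_i^+=\max(w_i,0)$ and $w_i^-=\min(w_i,0)$.

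\begin{theorem}\label{T5.1}
In cases (A) and (B), there are integrable Kruzhkov solutions $v_i^+\ge0$ and $v_i^-\le0$ of \eqref{scalar}, $1\le i\le n$, such that
\begin{equation}\label{main}
\lim_{t\to+\infty}\Big\|u(t)-\bar u-\sum_{i=1}^n\sum_\pm\big(R_i(v_i^\pm(t))-\bar u\big)\Big\|_1=0,
\end{equation}
and $\|w_i^\pm(t)-v_i^\pm(t)\|_1\to0$ along $\cT$. Moreover:

\noindent(1) If $(i,\pm)$ is linear, then $v_i^\pm(t,x)=\phi_i^\pm(x-\bar\lambda_it)$ is a traveling wave.

\noindent(2) Otherwise only the mass of $v_i^\pm$ matters: it may be replaced by any Kruzhkov solution with the same sign and the same mass.
\end{theorem}

\begin{proof}
We fix $i$, write $z=w_i$, and treat the sign $+$. Until the last paragraph, all times belong to $\cT$.

Let $M(t)=\|z^+(t)\|_1$. By order preservation, $(S_{\tau-T}z(T))^+\le S_{\tau-T}z^+(T)$, and the right side has mass $M(T)$. Hence $M(\tau)\le M(T)+\Delta_i(T)$ for $\tau\ge T$. By Theorem \ref{T4.1}, $M(t)$ has a finite limit $M_\infty$. The same ordering gives
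\[
\|z^+(\tau)-S_{\tau-T}z^+(T)\|_1\le2\Delta_i(T)+M(T)-M(\tau).
\]
Consequently
\begin{equation}\label{plus}
\Delta^+(T):=\sup_{\tau\ge T}\|z^+(\tau)-S_{\tau-T}z^+(T)\|_1\longrightarrow0\quad\text{as }T\to+\infty .
\end{equation}

Suppose that $a^*=0$, and take any $v_0\in X^+$ of mass $M_\infty$. Applying Lemma \ref{L5.2} to $z^+(T)$ and $S_Tv_0$, we get
\[
\limsup_{\tau\to+\infty}\|z^+(\tau)-S_\tau v_0\|_1\le\Delta^+(T)+|M(T)-M_\infty| .
\]
The right side tends to zero as $T\to+\infty$. So we may take $v_i^+(t)=S_tv_0$.

Suppose next that $a^*>0$. By Lemma \ref{L5.1} and \eqref{plus}, the quantity $e(t)=\|(z^+(t)-a^*)^+\|_1$ satisfies $\limsup_{t\to+\infty}e(t)\le\Delta^+(T)$ for every $T$. Thus $e(t)\to0$. On functions with values in $[0,a^*]$, the semigroup is the translation with speed $\bar\lambda_i$. Applying this to $\min(z^+(T),a^*)$ gives
\[
\|z^+(\tau,\cdot+\bar\lambda_i\tau)-z^+(T,\cdot+\bar\lambda_iT)\|_1\le\Delta^+(T)+2e(T),\qquad\tau\ge T .
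\]
Hence $z^+(t,\cdot+\bar\lambda_it)$ converges in $L^1$ to a function $\phi_i^+$ with values in $[0,a^*]$. The traveling wave $\phi_i^+(x-\bar\lambda_it)$ is a Kruzhkov solution, and we take it as $v_i^+$.

It remains to return to $u$. The function $U(w)-\bar u-\sum_{i,\pm}(R_i(w_i^\pm)-\bar u)$ vanishes identically in case (B), by \eqref{norm}. In case (A) it is smooth and vanishes on every axis, so it is bounded by $CP(w)$, where $P(w)=\sum_{j\ne l}|w_jw_l|$. By \eqref{time},
\[
\|P(w(t))\|_1\le\frac1\eps\int_t^{t+\eps}\|P(w(s))\|_1\md s+C\Omega(t,\eps).
\]
Therefore $\|P(w(t))\|_1\to0$, by \eqref{trans} and \eqref{equi}. This proves \eqref{main} along $\cT$. It extends to all times by lower semicontinuity of the norm, since $\cT$ is dense, $u$ is weakly-$*$ continuous, and the $v_i^\pm$ are continuous in $L^1$.
\end{proof}

We now make the profiles explicit. Let $\cL$ be the set of indices $i$ for which $\lambda_i\circ R_i$ is constant. We assume that for each $i\notin\cL$ there are an integer $m_i\ge1$ and $\beta_i\ne0$ such that
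\begin{equation}\label{order}
\lambda_i(R_i(s))=\bar\lambda_i+\beta_is^{m_i}+O(|s|^{m_i+1}).
\end{equation}
This assumption always holds when $f$ is analytic. The case $m_i=1$ is genuine nonlinearity at $\bar u$. For $M\ne0$, define $h=h(t)$ by
\[
\frac{m_i}{m_i+1}\,|\beta_i|\,t\,|h|^{m_i+1}=|M|,\qquad\sgn h=\sgn M,
\]
and put
\[
\cN_i[M](t,x)=
\begin{cases}
\displaystyle\sgn(M)\Big|\frac{x-\bar\lambda_it}{\beta_it}\Big|^{1/m_i}&\text{if $x-\bar\lambda_it$ lies between $0$ and $\beta_ih^{m_i}t$},\\[2mm]
0&\text{otherwise}.
\end{cases}
\]
We also put $\cN_i[0]=0$. This function has mass $M$. It consists of a centered rarefaction ending at an admissible shock of height $|h(t)|$, and it is an entropy solution for the flux $\bar\lambda_is+\beta_is^{m_i+1}/(m_i+1)$. When $m_i=1$, the sum $\cN_i[q]+\cN_i[-p]$ with $p,q\ge0$ is the $N$-wave of Lax.

\begin{theorem}\label{T5.2}
In cases (A) and (B), assume \eqref{order} for all $i\notin\cL$. Then there are integrable functions $\phi_i$ with values in $I_i$, for $i\in\cL$, and numbers $p_i,q_i\ge0$, for $i\notin\cL$, such that
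\[
\lim_{t\to+\infty}\Big\|u(t)-\bar u-\sum_{i\in\cL}\big(R_i(\phi_i(\cdot-\bar\lambda_it))-\bar u\big)-\sum_{i\notin\cL}\big(\cN_i[q_i]+\cN_i[-p_i]\big)(t)\,\bar r_i\Big\|_1=0 .
\]
If $m_i$ is even, then $p_iq_i=0$. Moreover,
\begin{equation}\label{mass}
\int_\R(u^0-\bar u)\md x=\sum_{i\in\cL}\int_\R\big(R_i(\phi_i)-\bar u\big)\md x+\sum_{i\notin\cL}(q_i-p_i)\,\bar r_i .
\end{equation}
\end{theorem}

\begin{proof}
For $i\in\cL$, Theorem \ref{T5.1} shows that $w_i(t,\cdot+\bar\lambda_it)$ converges in $L^1$ along $\cT$. The functions $\phi_i^\pm$ are the positive and negative parts of its limit $\phi_i$. This gives the first sum.

For $i\notin\cL$, the map
\[
s\longmapsto s\Big(\frac{\lambda_i(R_i(s))-\bar\lambda_i}{\beta_is^{m_i}}\Big)^{1/m_i}
\]
is smooth near $0$, with derivative $1$ at $0$. Extend it to an increasing diffeomorphism of $\R$ and take it as the parameter on the $i$th curve. This change depends only on the system. It affects neither $\bar r_i$, nor $\beta_i$, nor the notion of solution. We may thus assume from the start that $g_i'(s)=\bar\lambda_i+\beta_is^{m_i}$ for small $|s|$.

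Let $q_i$ and $-p_i$ be the masses of $v_i^+$ and $v_i^-$. After some time $t_0$, the waves $\cN_i[q_i]$ and $\cN_i[-p_i]$ are so small that they solve \eqref{scalar}. Applying Lemma \ref{L5.2} from time $t_0$, we get
\[
\|v_i^+(t)-\cN_i[q_i](t)\|_1+\|v_i^-(t)-\cN_i[-p_i](t)\|_1\longrightarrow0 .
\]
Since $R_i(s)-\bar u=s\bar r_i+O(s^2)$ and $\|\cN_i[M](t)\|_2\to0$, the convergence follows from \eqref{main}. Conservation of $\int(u-\bar u)\md x$ then gives \eqref{mass}.

Finally, let $m_i$ be even. Then $\cN_i[-p_i]=-\cN_i[p_i]$. The function $\min(w_i^+,-w_i^-)$ is identically zero. Along $\cT$, its $L^1$ distance to
\[
\min\big(\cN_i[q_i],\cN_i[p_i]\big)=\cN_i[\min(p_i,q_i)]
\]
tends to zero. The latter function has mass $\min(p_i,q_i)$, which must therefore vanish.
\end{proof}

In general $\phi_i$, $p_i$ and $q_i$ depend on the whole evolution. In the following situation they can be read off the initial data.

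\begin{corol}\label{C5.1}
In cases (A) and (B), assume that \eqref{order} holds with $m_i$ even for every $i$. Write $\int_\R(u^0-\bar u)\md x=\sum_iM_i\bar r_i$. Then
\[
\lim_{t\to+\infty}\Big\|u(t)-\bar u-\sum_{i=1}^n\cN_i[M_i](t)\,\bar r_i\Big\|_1=0 .
\]
In particular, the $L^1$ distance between any two such solutions whose data have the same mass tends to zero.
\end{corol}

\section{Examples}

We apply the results of Section 5 to nonlinear elasticity and to gas dynamics.

\subsection{Nonlinear elasticity}

Consider the system for the strain $\tau$ and the velocity $v$,
\begin{equation}\label{el}
\pa_t\tau-\pa_xv=0,\qquad\pa_tv-\pa_x\sigma(\tau)=0,
\end{equation}
where $\sigma$ is smooth, $\sigma'>0$, and $\tau\sigma''(\tau)>0$ for $\tau\ne0$. The Riemann invariants $v\pm\int_0^\tau\sqrt{\sigma'}$ are global coordinates on $\R^2$, and $v^2/2+\int_0^\tau\sigma$ is an entropy with positive definite Hessian. DiPerna \cite{Di83} proved that, for arbitrary bounded data, the solutions of \eqref{visc} remain in a box of Riemann invariants and converge almost everywhere along a subsequence. Every such limit falls under case (A), as soon as the data differ from a constant state $(\bar\tau,\bar v)$ by an integrable function.

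If $\bar\tau\ne0$, then $m_1=m_2=1$. The solution converges to two $N$-waves of Lax, even if it crosses the line $\tau=0$ on which genuine nonlinearity fails. If $\bar\tau=0$ and $\sigma'''(0)>0$, then $m_1=m_2=2$ and Corollary \ref{C5.1} applies. For $\sigma(\tau)=\tau+\tau^3$ and $\bar u=0$, the speeds are $\pm(1+\frac32\tau^2)+O(\tau^4)$ and the eigenvectors at $\bar u$ are $(1,\mp1)$. We obtain the following statement.

\begin{corol}
Let $\sigma(\tau)=\tau+\tau^3$ and $\tau^0,v^0\in L^1(\R)\cap L^\infty(\R)$. Put $M_\pm=\frac12\int_\R(\tau^0\mp v^0)\md x$, and
\[
\cN_\pm(t,x)=\sgn(M_\pm)\sqrt{\frac{2(\pm x-t)}{3t}}\quad\text{if } 0<\pm x-t<\tfrac32|M_\pm|^{2/3}t^{1/3},
\]
with $\cN_\pm=0$ elsewhere. Then every bounded entropy solution of \eqref{el} with these data satisfies
\[
\|\tau-\cN_--\cN_+\|_1+\|v-\cN_-+\cN_+\|_1\longrightarrow0\quad\text{as }t\to+\infty .
\]
\end{corol}

Thus all entropy solutions have the same explicit limit, although their uniqueness is not known.

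\subsection{Gas dynamics}

Isentropic flow in Lagrangian coordinates is described by \eqref{el} with $\sigma=-P$. Now $\tau>0$ is the specific volume, and the pressure satisfies $P'<0$ and $P''>0$. Consider a solution with values in a compact convex subset $\mathcal K$ of $\{\tau>0\}$, whose data differ from $\bar u\in\mathcal K$ by an integrable function. Assume that it satisfies the entropy inequalities, including the initial term, for all smooth entropies convex on $\mathcal K$. We may modify $P$ outside a neighborhood of the values of $\tau$ taken in $\mathcal K$, so that $-P'$ lies between two positive constants on $\R$. Then $\mathcal K$ is contained in a box of Riemann invariants, and we are in case (A). By Theorem \ref{T5.2}, every such flow converges in $L^1$ to two $N$-waves, whatever its amplitude and its total variation.

The full Euler system of a polytropic gas is not rich, but it is covered by case (B). For integrable perturbations of small total variation, with no condition on the support, the limit consists of two acoustic $N$-waves and one traveling entropy wave.

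\end{document}
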